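\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\sE{\mathcal E}\def\sF{\mathcal F}\def\sA{\mathcal A}\def\sB{\mathcal B}
\def\sN{\mathcal N}\def\fE{\mathfrak E}\def\bR{\mathbb R}\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{\bf Uniqueness of Brownian motion on polytope carpets, without non-diagonality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Barlow, Bass, Kumagai and Teplyaev showed that a generalized Sierpinski carpet carries only one locally symmetric Dirichlet form, up to a constant factor. We remove two of their four hypotheses, non-diagonality and the inclusion of borders. We also allow any regular polytope in place of the cube, and any symmetric weights on the cells. The form exists and is unique even when the elliptic Harnack inequality fails. An example shows that the remaining connectivity hypothesis cannot be weakened to connectedness of the carpet.
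\end{abstract}

\section{Introduction}

The Sierpinski carpet and the Menger sponge are made by cutting a cube into equal subcubes, keeping a union $F_1$ of some of them, and repeating inside each cube kept. Diffusions on such sets were constructed by Barlow and Bass \cite{BB1,BB3} and by Kusuoka and Zhou \cite{KZ}. Barlow, Bass, Kumagai and Teplyaev \cite[Theorem 1.2]{BBKT} proved that the local symmetries of the fractal determine the Dirichlet form up to a constant factor. They assume that
\begin{description}
\item[\rm(H1)] $F_1$ has all the symmetries of the cube;
\item[\rm(H2)] the interior of $F_1$ is connected;
\item[\rm(H3)] cubes of $F_1$ which touch are joined locally through facets (non-diagonality);
\item[\rm(H4)] $F_1$ contains the edges of the cube.
\end{description}
Their proof gives every invariant form an elliptic Harnack inequality, and then two-sided heat kernel bounds.

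Later work has enlarged the class of fractals. Cao and Qiu \cite{CQ1} proved uniqueness of the symmetric self-similar resistance form on planar unconstrained carpets, whose cells may leave the grid. In $\bR^3$ they proved existence when the faces are included and there is no local cut point \cite{CQ2}. Existence theorems for other cubical patterns and for polygon carpets are in \cite{Ki,CQW1}, and Murugan \cite{Mu} has given an analytic construction under (H1)--(H4). On the standard carpet, a uniqueness theorem adapted to anisotropic homogenization is proved in \cite{CCQ}, and one for $p$-energies in \cite{Ya}. For nested fractals, which are finitely ramified, uniqueness is a theorem of Sabot \cite{Sa}.

When $d\ge3$, condition (H3) matters for the method of \cite{BBKT}. Without it a set of capacity zero can disconnect the fractal locally, and the Harnack inequality is then false (Remark \ref{noEHI}). We show that existence and uniqueness still hold.

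Let $P\subset\bR^d$, $d\ge2$, be a regular convex polytope with symmetry group $G$. A \emph{pattern} is a finite family $(P_s)_{s\in I}$ of at least two copies of $P$, scaled by a factor $1/L<1$ and contained in $P$. We require that $G$ permutes them, and that any two are disjoint or meet in a common proper face. Choose similitudes $\Psi_s$ with $\Psi_s(P)=P_s$. We call their attractor $F$ a \emph{polytope carpet}. Let $q$ be the largest dimension of an intersection $P_s\cap P_{s'}$, $s\ne s'$. Our hypothesis is
\begin{description}
\item[\rm(C)] any two of the $P_s$ are joined by a chain in which consecutive members meet in dimension $q$.
\end{description}
Fix weights $p_s>0$ which sum to $1$ and are constant on $G$-orbits, and let $\mu$ be the self-similar measure with these weights. Let $\fE$ be the set of non-zero strongly local regular Dirichlet forms on $F$ which, at each level, are weighted sums of copies of one $G$-invariant form (Definition \ref{defE}). Neither scale invariance nor a particular reference measure is assumed.

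\begin{proposition}\label{exist}
If {\rm(C)} holds and $F$ is connected, then $\fE$ contains a Dirichlet form $\sE$ on $L^2(F,\mu)$ such that, for some $\kappa>1$,
\begin{equation}\label{ss}
\sE(f)=\kappa\sum_{s\in I}p_s\,\sE(f\circ\Psi_s),\qquad f\in C(F).
\end{equation}
\end{proposition}

The main result is the following.

\begin{theorem}\label{main}
Let $F$ be a polytope carpet satisfying {\rm(C)}, with any symmetric weights. Then any two elements of $\fE$ are proportional on $C(F)$, and each satisfies \eqref{ss}.
\end{theorem}

\begin{corollary}\label{cubes}
Theorem 1.2 of \cite{BBKT} holds in every dimension under {\rm(H1)} and {\rm(H2)} alone.
\end{corollary}

Theorem \ref{main} also covers triangular carpets and the octacarpet. With $q=0$ it covers the Sierpinski gaskets, the Vicsek set and the Lindstr\o m snowflake, so these cases of Sabot's theorem follow from the same argument. One might hope that symmetry and connectedness are always enough. They are not.

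\begin{theorem}\label{counter}
There is a pattern in the $23\times23$ square grid satisfying {\rm(H1)}, with $F_1$ and $F$ connected, which carries uncountably many pairwise non-proportional invariant Dirichlet forms in the sense of \cite{BBKT}.
\end{theorem}

\begin{remark}
Families of completely symmetric forms were found on the stretched Sierpinski gasket, which is not self-similar, in \cite{AFK}. A non-canonical diffusion on the standard carpet, necessarily with less symmetry, is constructed in \cite{CQW2}. We do not classify $\fE$ when (C) fails, and we do not treat cells which overlap in part of a face.
\end{remark}

Section 2 contains the definitions. In Section 3 we build cut-off functions, and in Section 4 we use them to estimate resistances. Proposition \ref{exist}, Theorem \ref{main} and Theorem \ref{counter} are proved in Sections 5, 6 and 7.

The last step of the proof is that of \cite{BBKT}: if all invariant forms are comparable with a uniform constant, then subtracting one from another shows that they are proportional. We reach comparability differently. A function of mean zero is a sum of terms with more and more reflection symmetry, and each term is dominated by functions whose supports fall into small pieces. Keeping only the pieces that meet a well chosen surface gives a cut-off function (Lemma \ref{cut}). With cut-off functions we compare the form with graph energies, in the tradition of \cite{BB2,KZ}. Each kind of contact between cells turns out either to conduct as well as a whole cell or to have capacity zero. No Harnack inequality is used.

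We write $\lesssim$ and $\asymp$ for bounds whose constants depend only on the pattern and the weights.

\section{Preliminaries}

\subsection{Two facts about Dirichlet forms}

Let $X$ be a compact metric space. Take a strongly local regular Dirichlet form on $L^2(X,\nu)$, where $\nu$ is any finite measure of full support; see \cite{FOT}. For $f\in C(X)$ put $\sE(f)=\sE(f,f)$ if $f$ is in the domain, and $\sE(f)=\infty$ otherwise. We call this functional an \emph{energy}. Together with $\nu$ it determines the form.

An energy is lower semicontinuous under uniform convergence. Lipschitz functions of several variables operate on it, and
\[
\sE(fg)^{1/2}\le\|f\|_\infty\sE(g)^{1/2}+\|g\|_\infty\sE(f)^{1/2}.
\]
Let $\Gamma(f)$ be the energy measure, normalized to have mass $\sE(f)$. By \cite[Lemma 2.7]{BBKT}, for each constant $c$,
\begin{equation}\label{level}
\Gamma(f)=\Gamma(g)\quad\text{on }\{f-g=c\}.
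\end{equation}

\begin{lemma}\label{select}
If $f\in C(X)$ and $f(x)\in\{g_1(x),\dots,g_r(x)\}$ for all $x$, where the $g_i$ have finite energy, then $\sE(f)\le\sum_i\sE(g_i)$.
\end{lemma}

\begin{proof}
We show by induction on $r$ that a continuous selection on an open set $U$ is locally of finite energy in $U$. Put $u=f-g_1$ and $u_\eps=u-((-\eps)\vee u\wedge\eps)$. Near a zero of $u$ we have $u_\eps=0$, and near any other point $f$ is a selection of $g_2,\dots,g_r$. So $u_\eps$ is locally of finite energy, and $\Gamma(u_\eps)\le\sum_i\Gamma(g_i-g_1)$ by \eqref{level}. If $\phi$ has finite energy and compact support in $U$, then $\sE(\phi u_\eps)$ stays bounded as $\eps\to0$. Hence $\sE(\phi u)<\infty$, which completes the induction. The bound follows from \eqref{level}.
\end{proof}

The next lemma is \cite[Theorem 2.1]{BBKT}, restated for energies.

\begin{lemma}\label{subtract}
Let $\sA\le\sB$ be energies which are finite on the same functions. Then $(1+\delta)\sB-\sA$, on these functions, is an energy for every $\delta>0$.
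\end{lemma}

\begin{proof}
The form lies between $\delta\sB$ and $(1+\delta)\sB$, so it is closable for the measure of $\sB$, with the same domain. It is strongly local. If $\bar f=0\vee f\wedge1$, then $\bar f$ and $f-\bar f$ are orthogonal for both $\sA$ and $\sB$ by \eqref{level}. This gives the Markov property.
\end{proof}

\subsection{Polytope carpets}

For a word $w\in I^k$ let $\Psi_w$ be the composed map and $p_w$ the product of the weights. Put $P_w=\Psi_w(P)$ and $F_w=\Psi_w(F)$. The $P_w$ are the \emph{cells} of level $k$. Two cells of one level are \emph{$j$-neighbours} if their intersection has dimension at least $j$. Both $F$ and $\mu$ are $G$-invariant.

Let $S_j$ be the union of the $j$-dimensional faces of $P$. For a $j$-face $\tau$ set
\[
m_j=\sum\{p_s:\dim(P_s\cap\tau)=j\}.
\]
This does not depend on $\tau$, and $m_d=1$. Let $j_0=\min\{j:m_j>0\}$.

\begin{lemma}\label{geom}
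{\rm(a)} Distinct cells of one level are disjoint or meet in a common face of dimension at most $q$. If $P_w\cap P_v=\Psi_w(\tau)$, there is $g\in G$ with $\Psi_v\circ g=\Psi_w$ on $\tau$.

{\rm(b)} A cell $P_w$ meets boundedly many cells $P_v$ of its level, and for these $p_v\asymp p_w$.

{\rm(c)} We have $m_{j_0}<\dots<m_d$. For $j\ge j_0$, the cells of level $k$ meeting $S_j$ have total weight $\lesssim m_j^k$. A $j$-face meets $F$ if and only if $j\ge j_0$.
\end{lemma}

\begin{proof}
(a) Since $G$ is transitive on flags, every isometry between faces of $P$ extends to an element of $G$. So if two cells meet in a common face $\sigma$, there is an isometry $\Phi$ from one to the other which fixes $\sigma$ pointwise, maps children to children, and preserves relative weights. If $Q,Q'$ are children of the two cells, then $Q\cap Q'=Q\cap\Phi^{-1}(Q')\cap\sigma$ is empty or a face of $Q$. The same holds for $Q'$, and (a) follows by induction.

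(b) The first claim follows by comparing volumes. Let $x\in P_w\cap P_v$. By (a), all cells of level $l$ containing $x$ have the same number $c_l$ of children containing $x$, with the same relative weights. The product of the $c_l$ is bounded, so $c_l>1$ for boundedly many $l$. At all other levels the letters of $w$ and $v$ have equal weights.

(c) Suppose $\dim(P_s\cap\tau)=j=\dim\tau<d$. At a relative interior point of $P_s\cap\tau$, the tangent cones of $P_s$ and $P$ are congruent and nested, hence equal. So $\dim(P_s\cap\tau')=j+1$ for every $(j+1)$-face $\tau'\supset\tau$, and $m_j\le m_{j+1}$. If equality held, $P_s\cap\tau'$ would have a facet in every facet of $\tau'$. It would then equal $\tau'$, which is impossible.

The weight $n_j(k)$ of the cells of level $k$ meeting a given $j$-face satisfies
\[
n_j(k+1)\le m_jn_j(k)+\sum_{i<j}n_i(k),\qquad n_j(k)\ge m_j^k.
\]
The other claims follow by induction on $j$.
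\end{proof}

We also use the barycentric subdivision of $P$. Each of its simplices is spanned by the barycentres of a flag $\tau_0\subset\dots\subset\tau_d=P$ and is a fundamental domain for $G$. The barycentric coordinates $b_0,\dots,b_d$ are $G$-invariant Lipschitz functions on $P$, and $S_j=\{b_{j+1}=\dots=b_d=0\}$. If $b_i(x)>0$, the face $\tau_i=\tau_i(x)$ is determined by $x$.

By Lemma \ref{geom}(a), the formulas $b^k_i(\Psi_wx)=b_i(x)$ and $\tau^k_i(\Psi_wx)=\Psi_w(\tau_i(x))$ are consistent on the union of the cells of level $k$. The face $\tau_i^k(y)$ is locally constant on $\{b_i^k>0\}$, and it lies in every cell of level $k$ containing $y$.

\subsection{Invariant Dirichlet forms}

\begin{definition}\label{defE}
A \emph{system of infinite depth} is a sequence $(\sE_n)_{n\ge0}$ of non-zero $G$-invariant energies on $F$ such that, for all continuous $f$,
\begin{equation}\label{system}
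\sE_n(f)=\sum_{s\in I}p_s\,\sE_{n+1}(f\circ\Psi_s).
\end{equation}
We write $\fE$ for the set of first terms $\sE_0$ of such systems.
\end{definition}

Consider a cubical pattern with equal weights. In \cite[Definition 2.15]{BBKT} a non-zero local regular conservative form $(\sE,\sF)$ on $L^2(F,\mu)$ is invariant if:
\begin{enumerate}
\item[(1)] restricting $f\in\sF$ to a cell and unfolding it by reflections gives an element of $\sF$;
\item[(2)] the forms induced on the cells by unfolding correspond under isometries of the cubes;
\item[(3)] $\sE$ is the sum of these forms at every level.
\end{enumerate}

\begin{lemma}\label{same}
Such a form belongs to $\fE$. Conversely, if all terms of a system come from regular forms on $L^2(F,\mu)$, its first term satisfies {\rm(1)--(3)}.
\end{lemma}

\begin{proof}
Let $\pi_n:F\to F$ be the folding at level $n$ followed by rescaling. It preserves $\mu$. The form $\sE_n(f)=\sE(f\circ\pi_n)$ is closed, Markov and strongly local, and it is $G$-invariant by (2). By (1) and (3), restriction to a cell maps $\sF$ boundedly onto its domain, so it is regular.

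If $\sE_n(f)<\infty$, then (3) at level $n+1$, applied to $f\circ\pi_n$, gives \eqref{system}. If the right side of \eqref{system} is finite, then $f\circ\pi_n$ is a continuous selection of unfolded functions of finite energy, and Lemma \ref{select} gives $\sE_n(f)<\infty$. For the converse, \eqref{system} gives (1)--(3) for continuous functions, and these are dense.
\end{proof}

If $j_0>q$, the sets $F_w$ of each level are disjoint. Then $F$ is disconnected, and \eqref{system} forces $\sE_0$ to vanish on step functions, hence everywhere. So $\fE$ is empty. \emph{Until Section 7 we assume {\rm(C)} and $j_0\le q$.} Then $F$ is connected. Two $q$-neighbours have children which are $q$-neighbours, so the cells of every level are connected through $q$-neighbours. From now on $j_0\le j\le q$.

We treat approximating networks alongside the forms on $F$. The \emph{cable system of depth $N$} starts from the star $X_N$ of segments joining the centre of $P$ to the barycentres of its $j_0$-faces. It carries the normalized length $\mu_N$ and the energy $\sE_N(f)=c\int|f'|^2$, where $c>0$. For $n<N$ put $X_n=\bigcup_s\Psi_s(X_{n+1})$ and $\mu_n=\sum_sp_s(\Psi_s)_*\mu_{n+1}$, and define $\sE_n$ on $X_n$ by \eqref{system}.

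A \emph{system} is either a cable system or a system of infinite depth. In the latter case $N=\infty$, $X_n=F$ and $\mu_n=\mu$. In both cases $X_n$ is connected and $G$-invariant, and meets exactly the faces of dimension at least $j_0$. Dropping the first terms of a system leaves a system, so estimates proved at level $0$ hold at all levels. Up to the factor $c$ there are only finitely many systems of bounded depth.

For $f\in C(X_0)$ and $|w|=k$ let $f_w=\mu_k(f\circ\Psi_w)$. For $a\in\bR^{I^k}$ put
\[
D_k^j(a)=\sum_{w,v\ j\text{-neighbours}}p_w(a_w-a_v)^2,\qquad
\omega(a)=\max_{w,v\ j_0\text{-neighbours}}|a_w-a_v|,
\]
and write $D_k^j(f)$ when $a_w=f_w$. For a $j$-face $\tau$ define
\[
R_j(n)=\sup\{\mu_n(u)^2:\ \sE_n(u)\le1,\ u=0\text{ on }\tau\cap X_n\},\qquad R(n)=R_q(n).
\]
These numbers lie in $(0,\infty]$. (A related bulk-to-face constant, and a telescoping of cell averages like the one below, are used in \cite{Mu}.) If $w,v$ are $j$-neighbours, then $f\circ\Psi_w-f\circ\Psi_v\circ g$ vanishes on a $j$-face for some $g\in G$. Hence
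\begin{equation}\label{lower}
D_k^j(f)\lesssim R_j(k)\,\sE_0(f).
\end{equation}
By (C),
\begin{equation}\label{mart}
\sum_{|w|=k}\sum_{s}p_{ws}(f_{ws}-f_w)^2\lesssim D^q_{k+1}(f).
\end{equation}
The cells of level $k$ with $\dim(P_w\cap\tau)=j$ have total weight $m_j^k$. Let $\bar f_k$ be the weighted mean of $f_w$ over these cells, so that $\bar f_0=\mu_0(f)$. By \eqref{mart} and Jensen's inequality,
\begin{equation}\label{chain}
|\bar f_{k+1}-\bar f_k|^2\lesssim m_j^{-k}D^q_{k+1}(f).
\end{equation}

\section{Cut-off functions and interpolation}

We fix a system. No constant will depend on it.

\subsection{Cutting along a surface}

\begin{lemma}\label{cut}
Let $\chi$ be a Lipschitz function on $P$. Let $f\in C(X_0)$ have finite energy and $\mu_0(f)=0$. Then there is a continuous $h\ge0$ such that
\[
h=0\text{ on }\{\chi\le0\},\qquad h\ge f-\tfrac12\text{ on }\{\chi\ge1\},\qquad \sE_0(h)\le C_\chi\sE_0(f).
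\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\chi$. Fix $l\ge1$ such that $\chi$ oscillates by at most $1/4$ on sets of diameter $2L^{-l}\operatorname{diam}P$.

\emph{Step 1: symmetrization.} Put $u_0=f$ and
\[
u_{k+1}=|G|^{-1}\sum_{|w|=l,\ g\in G}p_w\,u_k\circ\Psi_w\circ g\in C(X_{(k+1)l}).
\]
Each $u_k$ has mean zero, and $\sE_{kl}(u_k)\le\sE_0(f)$ by convexity. If $u\in C(X_n)$ is $G$-invariant, Lemma \ref{geom}(a) gives $U_nu\in C(X_0)$ with $(U_nu)\circ\Psi_w=u$ for all $|w|=n$. It satisfies $\sE_0(U_nu)=\sE_n(u)$. Let $\phi_0=f$ and $\phi_k=U_{kl}u_k$.

\emph{Step 2: domination of $\phi_k-\phi_{k+1}$.} Fix a simplex $\Delta$ of the barycentric subdivision. Put $W_i=\Delta\cap\{b_i=0\}$ for $i<d$, and $W_d=\Delta\cap S_q$. Call the maps $\Psi_w\circ g$, with $|w|=l$ and $g\in G$, \emph{charts}. Write $\alpha\sim_i\beta$ if two charts agree on $W_i$. These relations connect all charts, because the reflections in $W_0,\dots,W_{d-1}$ generate $G$ and the cells are connected through $q$-neighbours.

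Let $v_{k,i}$ be the $G$-invariant function on $X_{(k+1)l}$ which on $\Delta$ equals
\[
\sum_{\alpha\sim_i\beta}|u_k\circ\alpha-u_k\circ\beta|,
\]
and put $V_{k,i}=U_{(k+1)l}v_{k,i}$. Lemma \ref{select} gives $\sE_0(V_{k,i})\lesssim\sE_0(f)$. Since $u_{k+1}$ is an average of the functions $u_k\circ\beta$,
\begin{equation}\label{dominate}
|\phi_k-\phi_{k+1}|\le\sum_{i=0}^dV_{k,i}.
\end{equation}

The function $v_{k,i}$ vanishes on $\{b_i=0\}$ if $i<d$, and on $S_q$ if $i=d$. Partition $\{V_{k,i}>0\}$ according to the value of $\tau_i^{(k+1)l}$ if $i<d$. If $i=d$, partition it according to the unique cell of level $(k+1)l$ containing the point. The pieces $Z$ are open, and each lies in a union of cells of level $(k+1)l$ with a common point. So the interval $J_Z=[\inf_Z\chi,\sup_Z\chi]$ has length at most $1/4$, and also $\lesssim L^{-kl}$.

\emph{Step 3: choice of the surface.} Let $V_{k,i}^t$ equal $V_{k,i}$ on the pieces with $t\in J_Z$, and $0$ elsewhere. It is continuous. By Lemma \ref{select} and \eqref{level},
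\[
\int\sE_0(V^t_{k,i})\,dt=\sum_Z|J_Z|\,\Gamma(V_{k,i})(Z)\lesssim L^{-kl}\sE_0(f).
\]
The square roots of these bounds are summable in $k$. Hence for each $K$ there is $t\in[1/3,2/3]$ such that $\psi=\sum_{k<K}\sum_iV_{k,i}^t$ has $\sE_0(\psi)\lesssim\sE_0(f)$. This function vanishes on $\{\chi\le0\}$. By \eqref{dominate}, $f\le\psi+\|u_K\|_\infty$ on $\{\chi=t\}$.

If $N=\infty$, the values of $u_K$ are Riemann sums for $\mu(f)=0$, and we choose $K$ with $\|u_K\|_\infty\le1/2$. If $N<\infty$ we take $K=\lfloor N/l\rfloor$. Then $X_{Kl}$ is one of finitely many connected metric graphs, so $c\|u_K\|_\infty^2\lesssim\sE_0(f)$. In this case we add to $\psi$ the function $\|u_K\|_\infty(1-4|\chi-t|)_+$, whose energy is $\lesssim\sE_0(f)$.

In both cases $(f-\frac12)_+\le\psi$ on $\{\chi=t\}$. Set $h=(f-\frac12)_+$ on $\{\chi\ge t\}$ and $h=(f-\frac12)_+\wedge\psi$ on $\{\chi\le t\}$. This function is continuous, and Lemma \ref{select} bounds its energy.
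\end{proof}

\subsection{Collars and interpolation}

\begin{definition}
A \emph{$j$-collar} at level $n$ consists of $G$-invariant non-negative functions $\eta_0,\dots,\eta_j\in C(X_n)$ such that $\eta_i=0$ on $\{b_i=0\}$ and $\sum_i\eta_i\le1$, with equality on $S_j$. Its \emph{energy} is $\max_i\sE_n(\eta_i)$ and its \emph{mass} is $\mu_n(\sum_i\eta_i)$.
\end{definition}

The first $j+1$ functions of a $q$-collar form a $j$-collar. The sets $K_{i,j}=S_j\cap\{b_i\ge1/(d+1)\}$, $i\le j$, cover $S_j$. Suppose that $\xi_i$ is $G$-invariant with values in $[0,1]$, equals $1$ on $K_{i,j}$, and vanishes on $\{b_i=0\}$. Then we obtain a $j$-collar by setting
\begin{equation}\label{recipe}
\eta_i=\xi_i\big/\max(1,\xi_0+\dots+\xi_j).
\end{equation}

\begin{corollary}\label{collar}
For each finite $r$ with $0<r\le R(n)$ there is a $q$-collar at level $n$ with energy $\lesssim1/r$.
\end{corollary}

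\begin{proof}
Choose $u$ vanishing on a $q$-face, with $\mu_n(u)=1$ and $\sE_n(u)\le2/r$. Apply Lemma \ref{cut} to $f=1-u$ and $\chi=(d+1)b_i$. Use $\xi_i=1\wedge2\sum_{g\in G}h\circ g$ in \eqref{recipe}.
\end{proof}

Write $\osc_l(f)$ for the largest oscillation of $f$ on a cell of level $l$. For $a\in\bR^{I^k}$ put
\[
\|f-a\|_2^2=\sum_wp_w\,\mu_k\big((f\circ\Psi_w-a_w)^2\big),\qquad
\|f-a\|_\infty=\max_w\|f\circ\Psi_w-a_w\|_\infty.
\]

\begin{proposition}\label{interp}
For each $j$ let $\eta^j$ be a $j$-collar at level $k$, with finite energy $e_j$ and mass $\theta_j$. For each $a\in\bR^{I^k}$ there is $f\in C(X_0)$ with the following properties.
\begin{enumerate}
\item[\rm(a)] On $P_w$, the values of $f$ lie in the convex hull of the $a_v$ with $v$ at most $C_1$ steps from $w$ through $j_0$-neighbours. Here $C_1$ depends only on the pattern.
\item[\rm(b)] $\sE_0(f)\lesssim\sum_je_jD_k^j(a)$ and $\|f-a\|_2^2\lesssim\sum_j\theta_jD_k^j(a)$.
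\item[\rm(c)] $\osc_{k+l}(f)\lesssim\omega(a)\max_{i,j}\osc_l(\eta^j_i)$ whenever $k+l\le N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the constant functions $u_w=a_w$ on $X_k$. We modify them for $j=q,q-1,\dots,j_0$ in turn, so that after stage $j$
\begin{equation}\label{match}
u_w(x)=u_v(y)\quad\text{if $w,v$ are $j$-neighbours and }\Psi_wx=\Psi_vy.
\end{equation}
At stage $j$, let $\tau$ be an $i$-face of $P$ with $i\le j$, and put $\sigma=\Psi_w(\tau)$. Consider the cells $v$ which can be reached from $w$ through $j$-neighbours containing $\sigma$. Let $A_{w,\tau}$ be the mean of $u_v\circ g$ over all pairs $(v,g)$ with $v$ such a cell and $\Psi_v(g\tau)=\sigma$. Let $\eta_\tau$ equal $\eta^j_i$ on $\{b_i>0,\ \tau_i=\tau\}$, and $0$ elsewhere. By Lemma \ref{select} its energy is at most $e_j$. Define
\begin{equation}\label{update}
u'_w=u_w+\sum_{\dim\tau\le j}\eta_\tau\,(A_{w,\tau}-u_w).
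\end{equation}

Suppose $w\ne v$ are $j$-neighbours and $\Psi_wx=\Psi_vy$. If $b_i(x)>0$, then $\tau_i(x)$ and $\tau_i(y)$ give the same face $\sigma$ and the same class of cells. Also $y=g_0x$ for some $g_0\in G$. Thus $A_{w,\tau_i(x)}(x)=A_{v,\tau_i(y)}(y)$, and
\[
u'_w(x)-u'_v(y)=\Big(1-\sum_i\eta^j_i(x)\Big)\big(u_w(x)-u_v(y)\big).
\]
If the cells meet in dimension $j$, then $x\in S_j$ and the first factor vanishes. Otherwise the second vanishes by the previous stage. This proves \eqref{match}. Since $X_k$ meets no face of dimension below $j_0$, the final functions glue to some $f\in C(X_0)$.

The right side of \eqref{update} is a convex combination, which gives (a). For the same reason $|A_{w,\tau}-u_w|\le\delta_{j,w}$, where $\delta_{j,w}$ is the oscillation of $a$ within boundedly many steps of $w$ \emph{through $j$-neighbours}. By Lemma \ref{geom}(b), $\sum_wp_w\delta_{j,w}^2\lesssim D^j_k(a)$. The product rule gives
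\[
\sum_wp_w\sE_k(u'_w)\lesssim\sum_wp_w\sE_k(u_w)+e_jD_k^j(a),
\]
and also $|u'_w-u_w|\le\delta_{j,w}\sum_i\eta_i^j$. This proves (b).

Finally, the part of $X_k$ in a cell is connected. On it, either $\tau_i$ is constant or $\eta_i^j$ has a zero. Hence $\osc_l(\eta_\tau)\le\osc_l(\eta^j_i)$, and (c) follows from \eqref{update}.
\end{proof}

For $K\subset P$, let $\sN_k(K)$ be the union of the cells of level $k$ which meet a cell of level $k$ meeting $K$.

\begin{lemma}\label{shell}
There is a constant $k_1$ with the following property. Let $K\subset S_j$ be $G$-invariant, let $k_1\le k\le N$, and let $0<r\le R(k)$ be finite. Then there is a $G$-invariant $\zeta_k\in C(X_0)$, with values in $[0,1]$ and equal to $1$ on $\sN_k(K)$, such that
\[
\sE_0(\zeta_k)\lesssim m_j^k/r,\qquad \mu_0(\zeta_k)\lesssim m_j^k.
\]
Each cell of level $k$ on which $\zeta_k$ is not identically zero lies in $\sN_{k-k_1}(K)$.
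\end{lemma}

\begin{proof}
Count steps through intersecting cells. Let $a$ be the indicator of the cells within $C_1+1$ steps of a cell meeting $K$. Interpolate $a$ using the collar of Corollary \ref{collar} for every $j$, and average over $G$. The estimates follow from Proposition \ref{interp} and Lemma \ref{geom}(b),(c).

A cell on which $\zeta_k\not\equiv0$ is joined to some $x\in K$ by a chain of boundedly many cells of level $k$. Choose $i$ with $b_i^{k-k_1}(x)\ge1/(d+1)$. This coordinate varies by $O(L^{-k_1})$ along the chain, so it stays positive if $k_1$ is large. Then every cell of level $k-k_1$ meeting the chain contains $\tau_i^{k-k_1}(x)$, which proves the last claim.
\end{proof}

\section{Resistance estimates}

\subsection{The Poincar\'e inequality}

\begin{lemma}\label{poincare}
In every system the numbers $R(n)$ are finite, and
\[
R(n+1)\asymp R(n),\qquad R(n+k)\lesssim m_q^kR(n).
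\]
The best constant $T(n)$ in $\Var_{\mu_n}(f)\le T(n)\sE_n(f)$ satisfies $T(n)\asymp R(n)$.
\end{lemma}

\begin{proof}
If $f$ vanishes on a $q$-face, then $\bar f_1^{\,2}\lesssim R(1)\sE_0(f)$. With \eqref{chain} and \eqref{lower} this gives $R(0)\lesssim R(1)$.

Suppose that some $R(n)$ is infinite. Then $N=\infty$ and all later $R(k)$ are infinite. By Corollary \ref{collar} and Proposition \ref{interp}, every continuous function is a uniform limit of functions whose energies tend to zero. So $\sE_0=0$, a contradiction.

Take $K=S_q$ in Lemma \ref{shell}. As $m_q<1$, there is a constant $k_2$ such that $\mu_0(\zeta_k)\le1/2$ for $k\ge k_2$. We may assume $N\ge k_2$. Testing $R(0)$ with $1-\zeta_k$ gives $R(k)\lesssim m_q^kR(0)$ for $k\ge k_2$. For smaller $k$ use $R(k)\lesssim R(k_2)$.

The function $\zeta_{k_2}$ equals $1$ on a cell of level $k_2$, so its variance is $\gtrsim1$. Hence $T(0)\gtrsim R(k_2)\gtrsim R(0)$. Conversely, summing the martingale differences \eqref{mart} and using \eqref{lower},
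\[
\Var_{\mu_0}(f)\lesssim\sum_kR(k)\,\sE_0(f)\lesssim R(0)\sE_0(f).
\]
When $N<\infty$, the variance within the stars is covered by the term $k=N$.
\end{proof}

\begin{lemma}\label{thin}
If the integer $M$ is large and $n+2Mk_1\le N$, there is a $j$-collar at level $n$ with mass $\lesssim m_q^M$, with $\osc_{2Mk_1}(\eta_i)\lesssim1/M$, and with energy
\[
\lesssim M^{-2}\sum_{l=M+1}^{2M}\frac{m_j^{lk_1}}{R(n+lk_1)}.
\]
\end{lemma}

\begin{proof}
In \eqref{recipe} take $\xi_i=M^{-1}\sum_{l=M+1}^{2M}\zeta_{lk_1}$, with $K=K_{i,j}$. For large $M$ it vanishes on $\{b_i=0\}$. If one term is not identically zero on a cell of level $2Mk_1$, all earlier terms equal $1$ on that cell. So at most one term varies on each such cell. This bounds the oscillation and shows that the terms are orthogonal in energy.
\end{proof}

\subsection{Strong and weak contacts}

For $k\ge1$ let $t_k^j$ be the best constant in $\Var(a)\le t_k^jD_k^j(a)$, where the variance is taken with the weights $p_w$. Then $1\lesssim t_k^j<\infty$, and in every system
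\begin{equation}\label{two}
t_k^{j_0}\lesssim R(0)/R(k),\qquad R(0)\lesssim t_k^jR_j(k).
\end{equation}
For the first inequality, interpolate $a$ using Corollary \ref{collar} and apply Lemma \ref{poincare}:
\begin{equation}\label{vara}
\Var(a)\lesssim R(0)\sE_0(f)+\|f-a\|_2^2\lesssim\frac{R(0)}{R(k)}D_k^{j_0}(a).
\end{equation}
For the second, split the variance of $f$ into the variance of its averages at level $k$ and the variance within cells. Bound these by \eqref{lower} and Lemma \ref{poincare}, noting that $R(k)\le R_j(k)$.

Let $r_N$ be the value of $R(0)$ in the cable system of depth $N$ with $c=1$. Taking $k=N$ in \eqref{two} gives $r_N\asymp t_N^{j_0}$. Thus in every system
\begin{equation}\label{super}
R(k)\lesssim R(0)/r_k.
\end{equation}
In particular $r_{k+l}\gtrsim r_kr_l$, so $\kappa=\lim r_k^{1/k}$ exists. By Lemma \ref{poincare}, $1<1/m_q\le\kappa<\infty$.

\begin{definition}
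An index $j$ is \emph{strong} if $m_j\kappa>1$, and \emph{weak} otherwise. A sequence of systems, indexed by $\nu$, is \emph{normalized} if $R^\nu(0)=1$ and the depths are infinite or tend to infinity.
\end{definition}

\begin{lemma}\label{strong}
{\rm(a)} There is a normalized sequence of cable systems with $\liminf_\nu R^\nu(k)\ge\kappa^{-k}$ for all $k$.

{\rm(b)} The index $q$ is strong.

{\rm(c)} If $j$ is strong, then $R_j(n)\asymp R(n)$ in every system.
\end{lemma}

\begin{proof}
(a) The sequence $r_N((1-1/\nu)/\kappa)^N$ tends to zero as $N\to\infty$. Choose $N\ge\nu$ at which it is smaller than all earlier terms. Then $r_{N-k}/r_N\ge((1-1/\nu)/\kappa)^k$ for $k\le N$. Normalize the system of this depth.

(b) Suppose that $q$ is weak, and use the systems of (a). For large $\nu$, Lemma \ref{thin} gives a $q$-collar at level $0$ with energy $\lesssim1/M$ and mass at most $1/2$. Testing with $1-\sum_i\eta_i$ gives $1=R^\nu(0)\gtrsim M$, which is false for large $M$.

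(c) Let $f$ vanish on a $j$-face. If $N=\infty$, then $\bar f_k\to0$. If $N<\infty$, then $\bar f_N^{\,2}\lesssim m_j^{-N}R(N)\sE_0(f)$. By \eqref{chain}, \eqref{lower} and \eqref{super},
\[
|\mu_0(f)|\lesssim\big(R(0)\sE_0(f)\big)^{1/2}\sum_k(m_j^kr_k)^{-1/2}.
\]
The series converges because $m_j\kappa>1$.
\end{proof}

Let $j_1$ be the least strong index, and write $D_k=D_k^{j_1}$ and $t_k=t_k^{j_1}$. Thus $D_k$ counts only the strong contacts. By (C) it vanishes only on constants.

\begin{proposition}\label{extend}
For every normalized sequence and every $k\ge1$, we have $R^\nu(k)\asymp\kappa^{-k}$ for large $\nu$. Given $\delta>0$ and $a\in\bR^{I^k}$, there are $l$ and functions $f^\nu$ such that, for large $\nu$,
\begin{gather*}
\sE^\nu_0(f^\nu)\le C_\delta\kappa^kD_k(a),\qquad \|f^\nu-a\|_2^2\lesssim D_k(a),\\
\|f^\nu-a\|_\infty\lesssim\omega(a),\qquad \osc_l(f^\nu)\le\delta\,\omega(a).
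\end{gather*}
\end{proposition}

\begin{proof}
First assume that
\begin{equation}\label{tame}
\liminf_\nu R^\nu(n)\gtrsim\kappa^{-n}\quad\text{for all }n.
\end{equation}
We may suppose that $D_k(a)>0$. Apply Proposition \ref{interp} with the collars of Lemma \ref{thin}. For strong $j$ use a parameter $M$, depending only on $\delta$, large enough to give the bound on the oscillation. Since $R(n+1)\asymp R(n)$, these collars have energy at most $C_\delta/R^\nu(k)$.

For weak $j$ use a parameter $M'\ge M$. Since $m_j\kappa\le1$, \eqref{tame} shows that these collars have energy $\lesssim\kappa^k/M'$ for large $\nu$. Their mass is $\lesssim m_q^{M'}$. Choose $M'$, depending on $k$ and $a$, so that the weak terms in Proposition \ref{interp}(b) are at most $D_k(a)$.

As $R^\nu(k)\lesssim1$, we obtain the four estimates with $1/R^\nu(k)$ in place of $\kappa^k$. Taking $\delta=1$ and an extremal $a$, and arguing as in \eqref{vara}, we get
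\begin{equation}\label{tk}
t_k\limsup_\nu R^\nu(k)\lesssim1.
\end{equation}
For the sequence of Lemma \ref{strong}(a) this gives $t_k\lesssim\kappa^k$.

By \eqref{two} and Lemma \ref{strong}(c), $R(0)\lesssim t_kR(k)$ in every system. So \eqref{tame} holds for every normalized sequence. The same inequality gives $r_{N+k}\lesssim t_kr_N$, and iterating it gives $\kappa^k\lesssim t_k$. Now \eqref{tk} shows that $R^\nu(k)\lesssim\kappa^{-k}$ for large $\nu$.
\end{proof}

For $f\in L^2(F,\mu)$ define
\[
[f]^2=\sup_{k\ge1}\kappa^kD_k(f).
\]

\begin{theorem}\label{compare}
In every system of infinite depth, $R(n)\sE_n(f)\asymp[f]^2$ for all $n\ge0$ and $f\in C(F)$.
\end{theorem}

\begin{proof}
We may take $n=0$ and $R(0)=1$, and apply Proposition \ref{extend} to the constant sequence. By \eqref{lower} and Lemma \ref{strong}(c), $D_k(f)\lesssim\kappa^{-k}\sE_0(f)$. Conversely, the functions given by Proposition \ref{extend} for $a=(f_w)_{|w|=k}$ have energy $\lesssim[f]^2$ and converge uniformly to $f$ as $k\to\infty$. Lower semicontinuity finishes the proof.
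\end{proof}

\section{Existence}

Since $m_q<1$ we have $\mu(S_q)=0$, so the $F_w$ of one level overlap in null sets. We identify $a\in\bR^{I^k}$ with a step function. For $f\in L^\infty(F,\mu)$ put
\[
o(f)=\lim_{l\to\infty}\ \max\Big\{\operatorname*{ess\,osc}_{F_w\cup F_v}f:\ |w|=|v|=l,\ F_w\cap F_v\ne\emptyset\Big\}.
\]
This seminorm vanishes exactly when $f$ has a continuous version. Let $\sF=\{f\in L^2(F,\mu):[f]<\infty\}$.

\begin{lemma}\label{ext2}
For $\delta>0$ and $a\in\bR^{I^k}$ there is a bounded $f\in\sF$ with
\[
[f]^2\le C_\delta\kappa^kD_k(a),\quad \|f-a\|_2^2\lesssim D_k(a),\quad \|f-a\|_\infty\lesssim\omega(a),\quad o(f)\le\delta\,\omega(a).
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{extend} to normalized cable systems, with $\delta/2$. Along a subsequence all the averages $f^\nu_w$ converge. The limits form a bounded martingale, so they are the averages of some bounded $f$. For each $l$ and large $\nu$, \eqref{lower} gives $D_l(f^\nu)\lesssim\kappa^{-l}\sE^\nu_0(f^\nu)$. This proves the first bound, and the next two follow from Jensen's inequality. For the last, if $F_w\cap F_v\ne\emptyset$, then the two cells also share a point of the cable network.
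\end{proof}

For $a\in\bR^{I^k}$ and $l\le k$, Lemma \ref{ext2} gives
\begin{equation}\label{wm}
\kappa^lD_l(a)\lesssim[f]^2+\kappa^l\|f-a\|_2^2\lesssim\kappa^kD_k(a).
\end{equation}
Consider the functionals equal to $\kappa^kD_k$ on step functions of level $k$, and to $\infty$ elsewhere. As in \cite{GY}, we take a subsequential $\Gamma$-limit $Q$ in $L^2(F,\mu)$. Such a limit exists and is a lower semicontinuous quadratic form \cite[Theorems 8.5 and 11.10]{DM}. It is Markov and $G$-invariant, and \eqref{wm} gives
\begin{equation}\label{Q}
Q(f)\asymp[f]^2\asymp\liminf_k\kappa^kD_k(f).
\end{equation}
So $\sF$ is a Hilbert space under $Q+\|\cdot\|_2^2$, and its bounded elements are dense.

\begin{lemma}
$\sF\cap C(F)$ is dense in $\sF$ and in $C(F)$.
\end{lemma}

\begin{proof}
Let $f\in\sF$ be bounded with $o(f)>0$. Apply Lemma \ref{ext2} with $\delta=1/4$ to its averages at level $k$, obtaining $f^k$. These functions are bounded in $\sF$ and converge to $f$ in $L^2$, so they converge weakly in $\sF$. For large $k$,
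\[
o(f^k)\le o(f)/2,\qquad\|f^k-f\|_\infty\lesssim o(f).
\]
Both bounds pass to convex combinations. By Mazur's lemma, they are therefore satisfied by functions arbitrarily close to $f$ in $\sF$.

Repeat this step with summable errors. The resulting sequence converges in $\sF$ and in $L^\infty$. Its limit $g$ is continuous, is as close to $f$ in $\sF$ as we wish, and satisfies $\|g-f\|_\infty\lesssim o(f)$. This proves the first claim.

By Lemma \ref{ext2}, every continuous function is uniformly close to some $f\in\sF$ with $o(f)$ small. The corresponding $g$ proves the second claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
We have $D_{n+k}(f)\ge\sum_{|w|=n}p_wD_k(f\circ\Psi_w)$. Hence \eqref{Q} gives
\begin{equation}\label{sub}
\kappa^n\sum_{|w|=n}p_w[f\circ\Psi_w]^2\lesssim[f]^2.
\end{equation}
If a continuous $u$ vanishes on a $j_1$-face, then $|\mu(u)|\lesssim[u]$ by \eqref{chain}, since $m_{j_1}\kappa>1$. Argue as for \eqref{lower} and then apply \eqref{sub} in each cell of level $n$. For $f\in C(F)$ and $k\ge n$ this gives
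\[
\kappa^kD_k(f)\lesssim\kappa^k\sum_{|w|=k}p_w[f\circ\Psi_w]^2\lesssim\kappa^n\sum_{|w|=n}p_w[f\circ\Psi_w]^2.
\]
So $Q_n(f)=\kappa^n\sum_{|w|=n}p_wQ(f\circ\Psi_w)$ satisfies $Q_n\asymp Q$ on $C(F)$, uniformly in $n$, infinite values included.

We now average over $n$, following the idea of \cite{KZ}. Fix a Banach limit and put $\sE(f)=\operatorname{LIM}_nQ_n(f)$ on $\sF\cap C(F)$. This quadratic form is Markov, $G$-invariant and comparable to $Q$, and it satisfies \eqref{ss}. Its closure is thus a non-zero regular Dirichlet form with domain $\sF$. If $f$ is constant near the support of $g$, then $Q_n(f,g)=0$ for large $n$, so $\sE$ is strongly local. Finally, $\sE_n=\kappa^n\sE$ is a system.
\end{proof}

\section{Uniqueness}

We follow \cite[Section 5]{BBKT}, applied to whole systems.

\begin{proof}[Proof of Theorem \ref{main}]
Let $(\sA_n)$ and $(\sB_n)$ be systems of infinite depth. Let $\lambda_n$ and $\Lambda_n$ be the infimum and supremum of $\sB_n(f)/\sA_n(f)$ over non-constant $f\in\sF\cap C(F)$. By Theorem \ref{compare}, $0<\Lambda_n\le C\lambda_n<\infty$, where $C$ depends only on the pattern and the weights. By \eqref{system}, $\lambda_n$ is non-increasing and $\Lambda_n$ is non-decreasing. Their limits therefore satisfy
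\begin{equation}\label{diam}
0<\lambda\le\Lambda\le C\lambda<\infty.
\end{equation}
For $\delta>0$ the forms $(1+\delta)\sB_n-\lambda\sA_n$ are a system, by Lemma \ref{subtract}. Relative to $(\sA_n)$ its two limits are $\delta\lambda$ and $(1+\delta)\Lambda-\lambda$. Applying \eqref{diam} to this pair gives
\[
(1+\delta)\Lambda-\lambda\le C\delta\lambda.
\]
Letting $\delta\to0$ we get $\Lambda=\lambda$, so $\sB_0=\lambda\sA_0$. Identity \eqref{ss} follows from Proposition \ref{exist}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cubes}]
A pattern with one cube gives a single point. Otherwise, paths in the interior of $F_1$ can be chosen to avoid all faces of dimension $d-2$. So (H2) implies (C) with $q=d-1$, and we apply Lemma \ref{same} and Theorem \ref{main}. Identity \eqref{ss} extends to the whole domain by regularity.
\end{proof}

\begin{remark}\label{noEHI}
Here is a carpet covered by Corollary \ref{cubes} on which the Harnack inequality fails. Take $d=3$ and $L=9$. Around each point of $\{2/9,7/9\}^3$, remove the six adjacent cubes which do not lie along a main diagonal. Then (H1), (H2) and (H4) hold, and these eight points are local cut points of $F$.

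Let $\gamma\in(0,\infty)$ be the conductance between opposite facets, and let $f$ equal $0$ and $1$ on them. There are $65$ full rows of cubes joining these facets. Let $f_1,\dots,f_9$ be the rescaled restrictions of $f$ to the cubes of one row, and let $g\in G$ be the reflection exchanging the facets. Then $\frac12\sum_l(f_l-f_l\circ g)$ equals $\pm\frac12$ on the facets, so $\gamma\le9\sum_l\sE(f_l)$.

All weights equal $m_0$, so \eqref{ss} gives $m_0\kappa\le9/65$. Thus $0$ is weak, and by Lemma \ref{thin} and Proposition \ref{extend} the vertices of cells have capacity zero. Near a local cut point, the indicator of one side is therefore harmonic. This contradicts the elliptic Harnack inequality.
\end{remark}

\section{A connected carpet without uniqueness}

Label the squares of the $23\times23$ grid by $(i,j)$ with $|i|,|j|\le11$. Keep
\begin{itemize}
\item the squares with $ij=0$;
\item those with $\big||i|-|j|\big|\le1$ and $|i|,|j|\le10$;
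\item the four corner squares.
\end{itemize}
Each corner square meets the rest in one point. The other squares are connected through sides. Every column except the central one contains at most $7$ squares. We shall see that the cut points at the corners can carry an arbitrarily large extra resistance.

\begin{proof}[Proof of Theorem \ref{counter}]
We omit the equal weights from \eqref{system}, which only rescales each $\sE_n$. Let $Y_N$ be the star with arms of resistance $1$ to the midpoints of the sides, and arms of resistance $\theta\ge1$ to the corners. For $n<N$ define networks $Y_n$, with energies $\sE_n^N$, by iterating the pattern. Let $x_n$, $y_n$ and $z_n$ be the resistances in $Y_n$ between opposite midpoints, opposite corners and opposite sides. Constants below do not depend on $n$, $N$ or $\theta$.

\emph{Step 1: elementary bounds.} Folding a potential across a line of symmetry shows that any two midpoints are at resistance at most $2x_n$, and any two corners at most $2y_n$. Next,
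\begin{equation}\label{elem}
2y_{n+1}\le y_n\lesssim y_{n+1},\qquad x_n\le23\,x_{n+1},\qquad z_n\ge\tfrac{22}7\,z_{n+1}.
\end{equation}
The first pair holds because a current between corners crosses two corner cells in series, and touching cells share a corner. The next bound uses the middle row. For the last, let a potential rise by $1/22$ across each non-central column. Chaining through corners of nested cells now shows that $Y_n$ has resistance diameter $\lesssim y_n$.

\emph{Step 2: $x_n\asymp z_n$.} Clearly $z_n\le x_n$. Let $h$ be the potential equal to $0$ and $1$ at the left and right midpoints. For $0\le k\le N-n$ consider the cell of level $k$ containing the left midpoint. Take its two left corner children, or its two left corner arms if $k=N-n$. These pieces cover the left side of $Y_n$ apart from the midpoint.

Each piece is attached to the rest of $Y_n$ at one point $c$, so $h$ is constant on it. The value $h(c)$ is at most $1/x_n$ times the resistance from $c$ to the left midpoint. Hence $h(c)\lesssim\min(1,y_{n+k}/x_n)$. Within the piece, the resistance from $c$ to the left side is $\gtrsim y_{n+k}$, because the current must cross the corner cell or arm at $c$.

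So we can change $h$ on these pieces to make it vanish on the left side, at a cost in energy
\[
\lesssim\sum_k\min\big(1/y_{n+k},\ y_{n+k}/x_n^2\big)\lesssim1/x_n.
\]
The last bound uses \eqref{elem}. Doing the same on the right gives $1/z_n\lesssim1/x_n$.

\emph{Step 3: choice of $\theta$.} Let $u_n$ be the largest resistance from a corner to a midpoint. Then $y_n\le2u_n$. Cross the corner cell, go to a midpoint of the next cell, and continue through midpoints. This gives
\[
u_n\le y_{n+1}+u_{n+1}+Cx_{n+1}\le3u_{n+1}+Cx_{n+1}.
\]
If $\theta=1$, then $u_N=x_N$. By \eqref{elem} and Step 2,
\[
y_0\lesssim\sum_k3^kx_k\lesssim x_0\sum_k(21/22)^k.
\]
So $y_0/x_0\le C_0$ when $\theta=1$, with $C_0$ independent of $N$. As $\theta\to\infty$, $y_0$ tends to infinity while $x_0$ stays bounded.

Fix $a>C_0$. For each $N$ choose $\theta$ with $y_0/x_0=a$, and rescale the energies so that $x_0=1$. Uniformly in $N$, the resistance diameter of $Y_n$ is then $\lesssim2^{-n}a$, and $z_n\gtrsim23^{-n}$.

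\emph{Step 4: the limit.} Regard $\sE_n^N$ as a functional on $C([0,1]^2)$. Pass to a subsequence along which, for every $n$, it $\Gamma$-converges in the uniform norm to some $\sE_n$. The limit is a $G$-invariant Markov quadratic form which depends only on $f|_F$.

By the diameter bound, sequences of bounded energy are equicontinuous on the networks, and they extend equicontinuously to the square. Hence $\sE_n$ is closed in $L^2(F,\mu)$, and resistances between corners and between midpoints converge.

Take a column of any fixed level. The function equal to $0$ on its left, $1$ on its right, and the side-to-side potential in each of its cells has energy bounded in $N$. The same holds for rows. Products and maxima of such functions give cut-off functions of bounded energy between any two disjoint compact sets. Their limits separate points, so $\sE_n$ is regular.

\emph{Step 5: the identity \eqref{system}.} The inequality $\sE_n(f)\ge\sum_s\sE_{n+1}(f\circ\Psi_s)$ is immediate from $\Gamma$-convergence. For the converse, assume that the right side is finite. By lower semicontinuity we may compose $f$ with a $1$-Lipschitz function close to the identity, and so assume that $f$ is constant near each corner of a cell of level $1$. Choose recovery sequences for the $f\circ\Psi_s$. After composing them with $1$-Lipschitz functions tending to the identity, they are constant, and agree with each other, on fixed neighbourhoods of these corners.

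For two cells sharing a side, let $e^N$ be the difference of the two functions after reflection in that side. By the parallelogram law it is a recovery sequence for its limit $e$, which vanishes on the side. Let $T_\eps$ denote truncation to $[-\eps,\eps]$. Since $\sE^N_{n+1}$ is local,
\[
\limsup_N\sE_{n+1}^N(T_\eps e^N)\le\sE_{n+1}(e)-\sE_{n+1}(e-T_\eps e).
\]
The right side tends to $0$ with $\eps$, by lower semicontinuity. For large $N$ we have $T_\eps e^N=e^N$ on the side.

Multiply $T_\eps e^N$ by a cut-off function of bounded energy which is $1$ on that side outside the corner neighbourhoods, and $0$ on the other three sides. Subtracting the product in one of the two cells removes the mismatch. After this is done for every common side, the functions glue. The changes in energy and in uniform norm vanish as $N\to\infty$ and then $\eps\to0$. This proves \eqref{system}.

Iterating \eqref{system} shows that each $\sE_n$ is strongly local. By Lemma \ref{same}, $\sE_0$ is invariant in the sense of \cite{BBKT}. Its corner-to-corner resistance is $a$ times its midpoint-to-midpoint resistance. Different values of $a>C_0$ therefore give non-proportional forms.
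\end{proof}

\end{document}
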